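\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fX{\mathfrak{X}}
\newcommand\tU{\widetilde{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}

\begin{document}

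\title{Integral Hodge classes on del Pezzo fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integral Hodge class on a smooth quartic double fourfold is algebraic. The main step is to represent algebraic classes by complexes with a five-dimensional obstruction space, built from pairs of points on the fourfold. We also show that some smooth del Pezzo fourfolds of degree one carry non-algebraic integral Hodge classes. Thus, among the families of Fano fourfolds of index at least three, exactly one contains counterexamples to the integral Hodge conjecture.
\end{abstract}
\maketitle

\section{Introduction}
For a smooth complex projective variety $X$, put
$$Z^4(X):=\{\text{Hodge classes in }H^4(X,\ZZ)\}/\{\text{algebraic classes}\}.$$
The integral Hodge conjecture in degree four is the vanishing of this group. If $X$ is rationally connected, then $Z^4(X)$ is a finite birational invariant, isomorphic to the unramified cohomology group $H^3_{nr}(X,\QQ/\ZZ)$ \cite{BS83,CV12}. On a Fano fourfold the conjecture holds in all other degrees, by the Lefschetz theorem and by H\"oring and Voisin \cite{HV11}.

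Two kinds of fourfolds have been accessible so far. The first kind is fibered in quadrics over a surface \cite{CV12} or in cubic threefolds over a curve \cite{Vo13,CP18}. The second kind has cohomology of K3 type, so that $h^{3,1}=1$. It includes cubic fourfolds, treated by Voisin \cite{Vo07} (see also \cite{MO20}), and Gushel--Mukai fourfolds, treated by Perry \cite{Pe22}. In the opposite direction, Schreieder \cite{Sc19} has constructed a unirational fourfold with $Z^4\neq0$.

Among Fano fourfolds of index at least three, this leaves the del Pezzo fourfolds of degree two and one. The former are the \emph{quartic double fourfolds}, that is, the double covers of $\PP^4$ branched along a quartic. They have $h^{3,1}=5$, and the very general one is not stably rational \cite{HPT19}. The latter are the sextics in $\PP(1,1,1,1,2,3)$, with $h^{3,1}=24$. To our knowledge the conjecture was open in both cases. We prove the following.

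\begin{theorem}\label{thm:complex}
Let $X$ be a smooth quartic double fourfold and let $a\in H^4(X,\ZZ)$ be algebraic. There is a perfect complex $E$ on $X$ with
$$\dim\Ext^2(E,E)\le5,\qquad [E]=\kappa+\kappa'\in K_0(X),$$
where $c_1(\kappa)=0$, $c_2(\kappa)=a$, and $\kappa'$ extends to the family of all smooth quartic double fourfolds. If $X$ carries a regular integral Hodge class, then $E$ can be chosen so that the semiregularity map $\Ext^2(E,E)\to H^3(X,\Omega^1_X)$ is an isomorphism.
\end{theorem}

\begin{theorem}\label{thm:two}
For every smooth quartic double fourfold $X$ we have $Z^4(X)=0$.
\end{theorem}

\begin{theorem}\label{thm:one}
There are smooth del Pezzo fourfolds $X$ of degree one for which $Z^4(X)$ has even order. They are Zariski dense in their family.
\end{theorem}

By Fujita's classification \cite{Fu90}, every other Fano fourfold of index at least three is a cubic or is rational. Hence we obtain:

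\begin{corollary}
Let $X$ be a smooth Fano fourfold of index at least three which is not a del Pezzo fourfold of degree one. Then $X$ satisfies the integral Hodge conjecture in all degrees, and $H^3_{nr}(X,\QQ/\ZZ)=0$. The exception cannot be removed.
\end{corollary}

\begin{remark}
A Hodge class is \emph{regular} if its Hodge locus is smooth of the expected codimension five; see \S2. No such hypothesis is made in Theorem \ref{thm:two}.
\end{remark}

\subsection{Organization of the paper}
Section 2 reduces Theorem \ref{thm:two} to a variational statement. The reduction uses Green's density criterion \cite{CHM88}, which Voisin \cite{Vo06} brought to the integral Hodge conjecture. In \cite{MO20,Pe22} a class is carried along its own Hodge locus to a convenient fiber. We carry only its residue modulo a fixed integer, along a chain of Hodge loci.

Section 3 contains some computations in the singularity category of the cone over $X$. In Section 4 we prove Theorem \ref{thm:complex}, by adapting the method of killing obstructions with elementary modifications that de Jong used on surfaces \cite{dJ04}. Theorem \ref{thm:two} follows in Section 5. The last section proves Theorem \ref{thm:one} by a specialization argument in the tradition of \cite{Ko92,BO20}.

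\section{Hodge loci and a criterion}

\subsection{Regular classes}
Let $A=\CC[x_0,\dots,x_4]$, let $U\subset A_4$ be the set of smooth quartics, and let $\fX\to U$ be the family $w^2=f(x)$. We write $h$ for the pullback of the hyperplane class. Over the universal cover $\tU$ we identify all the groups $H^4(X_u,\ZZ)$ with one lattice $\Lambda$.

Since $h^{4,0}=0$, a class $\lambda\in\Lambda_\RR$ defines a holomorphic section $s_\lambda$ of the bundle $\cH^{1,3}=(\Lambda\otimes\cO_{\tU})/F^2$. Its zero set $V_\lambda$ is the locus where $\lambda$ has type $(2,2)$. We call $\lambda$ \emph{regular} at $u$ if $u\in V_\lambda$ and $ds_\lambda:T_u\tU\to H^{1,3}(X_u)$ is surjective.

We shall use two standard facts.
\begin{enumerate}[(F1)]
\item The locus where $a\in\Lambda$ is algebraic is a countable union of closed analytic subsets, by the properness of the components of the relative Hilbert scheme. If it contains a nonempty open part of an irreducible analytic set, it therefore contains that set.
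\item (Green's criterion) Let $Y\subset\tU$ be a complex submanifold, let $u\in Y\cap V_\lambda$, and assume that $ds_\lambda|_{T_uY}$ is surjective. By the implicit function theorem, every $\lambda'$ in a narrow open cone around $\lambda$ is regular at some point of $Y$ close to $u$. Such a cone meets every coset of every finite index subgroup of $\Lambda$.
\end{enumerate}

\begin{lemma}\label{lem:green}
Let $\Theta\subset T_u\tU=A_4$ be a subspace of codimension at most $30$. There is a real class $\lambda$ of type $(2,2)$ at $u$ such that $ds_\lambda|_\Theta$ is surjective.
\end{lemma}
\begin{proof}
Let $J$ be the Jacobian ring of $f$. By Griffiths' residue theory \cite{Vo03,St77}, the spaces $H^{3,1}$, $H^{2,2}_{prim}$, $H^{1,3}$ are $J_1$, $J_5$, $J_9$, and $ds_\lambda$ is multiplication by $\lambda\in J_5$, up to a nonzero constant. By Macaulay duality, $\lambda\Theta\ne J_9$ if and only if $\lambda$ is orthogonal to $x\Theta\subset J_5$ for some nonzero $x\in J_1$.

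We have $\dim J_5=51$. The ring $J/x$ is a quotient of a complete intersection of four cubics in four variables, so $\dim(J/x)_5\le16$. Hence $\dim x\Theta\ge51-16-30=5$. As $[x]$ varies in $\PP^4$, the bad classes $\lambda$ lie in a proper algebraic subset of $J_5$. This subset cannot contain all real classes.
\end{proof}

\begin{lemma}\label{lem:bound}
There is an integer $m>0$ such that $mZ^4(X_u)=0$ for all $u$.
\end{lemma}
\begin{proof}
The geometric generic fiber is rationally connected. So some multiple $m\Delta$ of its diagonal is rationally equivalent to $m(\mathrm{pt}\times X)$ plus a cycle which does not dominate the second factor \cite{BS83}. This relation specializes to every $X_u$, with the same $m$ (cf.~\cite{Vo15}). Applied to a Hodge class $a$, it expresses $ma$ as a sum of pushforwards of integral Hodge classes in $H_4$ of smooth projective varieties of dimension at most three. These are algebraic by the Lefschetz theorem.
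\end{proof}

In particular, two Hodge classes on the same fiber which are congruent modulo $m\Lambda$ are either both algebraic or both non-algebraic.

\subsection{The criterion}
Submanifolds below are complex and locally closed.

\begin{theorem}\label{thm:criterion}
We have $Z^4(X_u)=0$ for all $u$, provided that the following condition holds:

$(\ast)$ Let $a\in\Lambda$, let $Y\subset V_a$ be a connected submanifold, and let $u\in Y$. If $a$ is algebraic at $u$ and $X_u$ carries a regular integral Hodge class, then $a$ is algebraic at every point of $Y$.
\end{theorem}
\begin{proof}
\textbf{Step 1.} Let $\cR$ be the space of pairs $(u,\lambda)$ with $\lambda$ regular at $u$. It surjects onto $\tU$ by Lemma \ref{lem:green}. Fix a coset $c\in\Lambda/m\Lambda$. Call $(u,\lambda)\in\cR$ a \emph{$c$-point} if $\lambda$ is a positive multiple of some $a\in c$, and call this point algebraic if $a$ is algebraic at $u$. The $c$-points are dense in $\cR$ by (F2). We claim that either all of them are algebraic or none is.

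Say that two classes $\lambda,\mu$ of type $(2,2)$ at $u$ are transverse if $(ds_\lambda,ds_\mu)$ is surjective. In that case the components of $s_\lambda$ and $s_\mu$ are part of a coordinate system on a small polydisc around $u$. For $(\lambda',\mu')$ close to $(\lambda,\mu)$, the traces of $V_{\lambda'}$ and $V_{\mu'}$ on this polydisc are connected submanifolds, along which $\lambda'$ and $\mu'$ are regular, and they meet each other. Apply $(\ast)$ along the two submanifolds and Lemma \ref{lem:bound} at a common point. We find that the $c$-points close to $(u,\lambda)$ or to $(u,\mu)$ are all algebraic or all non-algebraic.

Given two regular classes $\lambda_1,\lambda_2$ at $u$, Lemma \ref{lem:green} applied to $\ker ds_{\lambda_1}\cap\ker ds_{\lambda_2}$ gives a class transverse to both. So the algebraicity of the $c$-points near $(u,\lambda)$ is a locally constant function on $\cR$ which depends only on $u$. A regular class extends to a continuous family of regular classes at nearby points, so this function is locally constant on $\tU$. As $\tU$ is connected, the claim follows. We call $c$ \emph{good} if the $c$-points are algebraic.

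\smallskip\noindent\textbf{Step 2.} Let $Y\subset V_a$ be a connected submanifold of codimension at most $30$ in $\tU$. By Lemma \ref{lem:green} and (F2), some $a'\in a+m\Lambda$ is regular at a point of $Y$. By Lemma \ref{lem:bound} and $(\ast)$, the class $a$ is algebraic along $Y$ if and only if $a+m\Lambda$ is good.

Every irreducible component of $V_a$ has codimension at most five, and we may take $Y$ to be its smooth locus. By (F1), it remains to show that every coset is good.

\smallskip\noindent\textbf{Step 3.} Let $c,c'$ be good. Approximating the rays of a transverse pair, we find $a\in c$ and $a'\in c'$ which are transverse at some point. There $a+a'$ is regular and algebraic, so $c+c'$ is good. Hence the union $\Lambda'$ of the good cosets is a subgroup of $\Lambda$. It is invariant under monodromy.

Consider the fiber $X=\{w^2=\sum x_i^4\}$, fix $\zeta$ with $\zeta^4=-1$, and take the planes
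\begin{align*}
\Pi&=\{x_1=\zeta x_2,\ x_3=\zeta x_4,\ w=x_0^2\},\\
\Pi^\pm&=\{x_1=-\zeta x_2,\ x_3=-\zeta x_4,\ w=\pm x_0^2\}.
\end{align*}
The plane $\Pi$ persists as long as the restriction of $f$ to its image in $\PP^4$ is unchanged. This is a condition of codimension $15$, so $[\Pi]\in\Lambda'$ by Step 2.

The lattice $\Lambda_0=(h^2)^\perp$ is generated by the vanishing cycles of nodal degenerations. Indeed, put $H=X\cap\{x_0=0\}$. The exact sequence $H_4(X\setminus H)\to H_4(X)\to H_2(H)=\ZZ$ shows that $H_4(X\setminus H)$ maps onto $\Lambda_0$. Moreover $X\setminus H$ is the Milnor fiber of $w^2-x_1^4-\dots-x_4^4$, which can be morsified within our family. The vanishing cycles are conjugate up to sign, because the discriminant in $A_4$ is irreducible.

The Picard--Lefschetz formula now gives $([\Pi]\cdot\delta)\delta'\in\Lambda'$ for all vanishing cycles $\delta,\delta'$. The integers $[\Pi]\cdot\delta$ have no common divisor, since $[\Pi^+]-[\Pi^-]\in\Lambda_0$ has intersection number $1$ with $[\Pi]$. So $\Lambda_0\subset\Lambda'$. Finally $[\Pi]\cdot h^2=1$, so $\Lambda=\Lambda_0+\ZZ[\Pi]=\Lambda'$.
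\end{proof}

\section{Modules over the cone}

Fix a smooth quartic double fourfold $\pi:X\to\PP^4$, and put
$$R=\bigoplus_jH^0(X,\cO(j))=A[w]/(w^2-f),\qquad\deg w=2.$$
This is a five-dimensional Gorenstein ring with an isolated singularity, and $\omega_R=R(-3)$. All modules are graded and finitely generated. Subscripts on $\Hom$ and $\Ext$ groups denote graded pieces.

\subsection{The singularity category}
Let $\cD$ be the quotient of the bounded derived category of graded $R$-modules by the perfect complexes. We recall three results.
\begin{enumerate}[(D1)]
\item For modules $M,N$, the group $\Hom_\cD(M,N(j)[i])$ is the $i$-th cohomology of $\Hom_R(C_\bullet,N)_j$, where $C_\bullet$ is a complete free resolution of $M$. For $i>5$ it equals $\Ext^i_R(M,N)_j$ \cite{Bu21}.
\item The Serre functor of $\cD$ is $(-3)[4]$. This is Auslander--Reiten duality; see \cite[\S5]{KMV11}.
\item There is a fully faithful exact functor $\Psi:\cD\to D^b(X)$, which sends an object to the sheafification of a suitable complex representing it \cite{Or09}. In particular, $[\Psi M]-[\widetilde M]$ is a combination of the classes $[\cO(j)]$.
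\end{enumerate}

Let $\tau M$ be the module $M$ with the action of $w$ replaced by its negative. The map $z\mapsto w\otimes z-1\otimes wz$ gives a functorial exact sequence
\begin{equation}\label{eq:tau}
0\to\tau M(-2)\to R\otimes_AM\to M\to0,
\end{equation}
whose middle term is perfect. Hence $[2]\cong(4)$ on $\cD$, and the Serre functor is $(1)[2]$. We put
$$T^i(M,N):=\Hom_\cD(M,N(1)[i]).$$
Then for all objects of $\cD$ we have
\begin{equation}\label{eq:dual}
\Hom_\cD(N,M[2])\cong T^0(M,N)^\vee .
\end{equation}

\begin{lemma}\label{lem:change}
For modules $M,N$, the space $T^i(M,N)$ has a finite filtration whose graded pieces are subquotients of the spaces
$$K^{i,n}=\{e\in\Ext_A^{i+n}(M,N)_{1-2n}\ :\ we=(-1)^new\},\qquad n\ge-i.$$
\end{lemma}
\begin{proof}
Put $Q_n=\Ext_R^{i+n}(\tau^nM,N)_{1-2n}$. From \eqref{eq:tau} we get exact sequences
\begin{equation}\label{eq:long}
\Ext_A^{i+n-1}(M,N)_{1-2n}\to Q_{n-1}\to Q_n\to\Ext_A^{i+n}(M,N)_{1-2n}.
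\end{equation}
The last map takes values in $K^{i,n}$. By (D1), the direct system $(Q_n)$ stabilizes to $T^i(M,N)$.
\end{proof}

\begin{lemma}\label{lem:negative}
Suppose that $M$ has Castelnuovo--Mumford regularity at most one over $A$, and that $N_j=0$ for $j<0$.
\begin{enumerate}[\rm(a)]
\item If $M/RM_0$ has finite length and $N$ has no nonzero submodule of finite length, then $T^i(M,N)=0$ for $i<0$.
\item The kernel of $\Hom_R(M,N)_1\to T^0(M,N)$ consists of the maps $we+ew$ with $e\in\Hom_A(M,N)_{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $\Ext^l_A(M,N)$ lives in degrees $\ge-l-1$. So for $i<0$ the only possibly nonzero $K^{i,n}$ is $K^{-1,1}=\Hom_R(\tau M,N)_{-1}$. A map in this space kills $M_0$, so its image has finite length and is zero. This proves (a).

For $i=0$, the first term of \eqref{eq:long} vanishes when $n\ge2$. When $n=1$, the first map of \eqref{eq:long} is $e\mapsto we+ew$. This proves (b).
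\end{proof}

\subsection{Pairs of points}
Let $G$ be the Hilbert scheme of length two subschemes of $X$. It is smooth and projective of dimension eight. To $\xi\in G$ we attach the graded $R$-algebra
$$P_\xi=\CC\oplus\bigoplus_{j\ge1}H^0(\xi,\cO(j)).$$
It has no nonzero submodule of finite length, and its regularity is at most one. The map $R\to P_\xi$ is surjective in degrees $\ge2$. Thus Lemma \ref{lem:negative}(a) gives
\begin{equation}\label{eq:neg}
T^i(P_\xi,P_\eta)=0\qquad(i<0,\ \xi,\eta\in G).
\end{equation}

Let $G^0\subset G$ be the open set of subschemes which $\pi$ embeds in $\PP^4$. Its complement consists of the fibers of $\pi$ and has codimension four. A point $\xi\in G^0$ spans a line $\ell_\xi\subset\PP^4$. The fibers of $\xi\mapsto\ell_\xi$ parametrize length two subschemes of locally planar curves, so they have dimension at most two. Hence, for fixed $\xi$, the $\eta$ with $\ell_\eta\cap\ell_\xi\neq\emptyset$ form a subset of codimension at least two.

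\begin{lemma}\label{lem:pairs}
Let $\xi,\eta\in G^0$.
\begin{enumerate}[\rm(a)]
\item If $\ell_\xi\cap\ell_\eta=\emptyset$, then $T^0(P_\xi,P_\eta)=0$.
\item If $\xi$ is general, multiplication gives an isomorphism $(P_\xi)_1\cong T^0(P_\xi,P_\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A_\ell$ be the coordinate ring of $\ell=\ell_\xi$, and put $R_\ell=R\otimes_AA_\ell$. The kernel $I_\xi$ of the surjection $R_\ell\to P_\xi$ is free over $A_\ell$, with a basis $g_1,\,w-g_2$, where $g_1,g_2$ are binary quadratic forms. Since $R_\ell$ is perfect, $P_\xi\cong I_\xi[1]$ in $\cD$. So we can apply Lemma \ref{lem:change} to the ideals.

(a) Resolve $I_\xi$ by the Koszul complex on three linear equations of $\ell_\xi$. We may assume that two of them restrict to coordinates on $\ell_\eta$ and that the third vanishes there. Thus $\Ext^n_A(I_\xi,I_\eta)$ is nonzero only for $n=2,3$, and then it is concentrated in degree $-n\neq1-2n$. Hence all $K^{0,n}$ vanish.

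(b) The same resolution gives $\Ext_A^n(I_\xi,I_\xi)=\bigwedge^n\CC^3\otimes\End_{A_\ell}(I_\xi)(n)$, which lives in degrees $\ge-n$. So $K^{0,n}=0$ for $n\ge2$. The curve $\pi^{-1}(\ell)$ is smooth of genus one. A nonzero element of $K^{0,1}$ would give a nonzero map $\tau I_\xi\to I_\xi$ of degree zero. Then $\xi$ would be linearly equivalent to its image under the covering involution, which is false for general $\xi$. Finally $K^{0,0}=(R_\ell)_1$ has dimension two, because $R_\ell$ is normal.

So $\dim T^0(P_\xi,P_\xi)\le2$. The two-dimensional space $(P_\xi)_1$ injects into it by Lemma \ref{lem:negative}(b), since $P_\xi$ is generated over $A$ in degree zero.
\end{proof}

\section{Semiregular complexes}

We now prove Theorem \ref{thm:complex}. A vector bundle on $G$ gives a module $M$ with many maps to the modules $P_\xi$. The complex $E$ will be the cone of a large general collection of these maps.

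\subsection{Notation and conventions}
Let $\cZ\subset G\times X$ be the universal subscheme, with projections $p$ to $G$ and $q$ to $X$. It is the blow-up of $X\times X$ along the diagonal. The modules $P_\xi$ are the fibers of
$$\cM=\bigoplus_{j\ge0}\cM_j,\qquad\cM_0=\cO_G,\quad\cM_j=p_*q^*\cO(j)\ \ (j\ge1).$$
Note that $H^0(G,\cM_1)=H^0(X,\cO(1))=A_1$. Let $\cJ\subset\cO_G$ be the annihilator of $\cM_2/A_2\cM_0$. It is the unit ideal on $G^0$.

Fix an ample line bundle $L$ on $G$ which extends to the relative Hilbert scheme of $\fX/U$. Let $\cF_0$ be any nonzero vector bundle on $G$, and put
$$\cF=\cF_0\otimes L^k,\qquad M=H^0(G,\cF\otimes\cM),\qquad k\gg0.$$
Serre vanishing for $G\times\operatorname{Spec}A\to\operatorname{Spec}A$ applies to all graded pieces at once. So we may assume:
\begin{enumerate}[(i)]
\item $\cF\otimes\cM$ has no higher cohomology, and $\cF\otimes\cJ$ is globally generated;
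\item $AM_0=H^0(G,\cF\otimes A\cM_0)$, and $RM_0$ contains $M_j$ for all $j\ge2$;
\item $M$ has regularity at most one over $A$.
\end{enumerate}
For (iii), the $i$-th Koszul homology of $\cM$ vanishes in degrees $>i+1$, because this holds on every fiber. For $k\gg0$ the functor $H^0(G,\cF\otimes-)$ commutes with this homology.

By Lemma \ref{lem:negative}(a) we have
\begin{equation}\label{eq:negM}
T^i(M,P_\xi)=0\qquad(i<0,\ \xi\in G).
\end{equation}
A point $z=(\xi,\theta)$ of the total space of $\cF^\vee$ defines an evaluation map $e_z:M\to P_\xi$.

\subsection{Evaluation maps}
Let $N$ be $M$ or one of the $P_\xi$, with minimal complete resolution $C_\bullet$. The complex $\Hom_R(C_\bullet,\cM)_1$ consists of vector bundles on $G$. It is bounded below, because the generators of $C_n$ have very negative degree for $n\ll0$. By (D1) and (i), its fiber at $\eta$ computes $T^*(N,P_\eta)$, and the hypercohomology of its tensor product with $\cF$ is $T^*(N,M)$.

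By \eqref{eq:neg} and \eqref{eq:negM}, this complex is fiberwise exact, hence locally split, in negative degrees. So we can replace it by its truncation
$$\cK_N=[\cK^0_N\to\cK^1_N\to\cdots],$$
which is a complex of vector bundles with the same two properties.

\begin{lemma}\label{lem:inj}
For $\xi\in G^0$, the map
$$\mu_\xi:\cF_\xi^\vee\otimes(P_\xi)_1\to T^0(M,P_\xi),\qquad\theta\otimes\psi\mapsto\psi\,e_{(\xi,\theta)},$$
is injective.
\end{lemma}
\begin{proof}
Regard an element of the kernel as a linear map $\nu:\cF_\xi\to(P_\xi)_1$. By Lemma \ref{lem:negative}(b), there is $e\in\Hom_A(M,P_\xi)_{-1}$ with
$$\nu(s(\xi))=we(s)+e(ws)\qquad\text{for all }s\in M_0=H^0(G,\cF).$$
The map $e$ kills $M_0$, hence $AM_0$. If $s$ is a section of $\cF\otimes\cJ$, then $ws\in AM_0$ by (ii), so $\nu(s(\xi))=0$. These sections span $\cF_\xi$ by (i), so $\nu=0$.
\end{proof}

\begin{lemma}\label{lem:detect}
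Let $\xi\in G^0$. Then $T^0(P_\xi,M)=0$. If $\gamma\in T^1(P_\xi,M)$ is nonzero, then $e_z\gamma\ne0$ for general $z$.
\end{lemma}
\begin{proof}
Take $N=P_\xi$. By Lemma \ref{lem:pairs}(a), the map $\cK_N^0\to\cK_N^1$ is injective on fibers outside a closed subset of codimension at least two. So it is injective with torsion free cokernel. Thus $\cH^0(\cK_N)=0$, and $\cH^1(\cK_N)$ is torsion free. It follows that $T^0(P_\xi,M)=0$ and
$$T^1(P_\xi,M)=H^0(G,\cF\otimes\cH^1(\cK_N)).$$
A nonzero section of this sheaf has a nonzero value at a general point $\eta$, where the fiber is $\cF_\eta\otimes T^1(P_\xi,P_\eta)$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $\varphi\in T^0(M,M)$. Suppose that $e_z\varphi\in(P_\xi)_1\,e_z$ for a Zariski dense set of points $z=(\xi,\theta)$. Then $\varphi$ is multiplication by an element of $A_1$.
\end{lemma}
\begin{proof}
We have $T^0(M,M)\subset H^0(G,\cF\otimes\cK^0_M)$. So $\varphi$ is determined by the bundle map $\widehat\varphi:\cF^\vee\to\cK^0_M$, $z\mapsto e_z\varphi$. Over $G^0$, Lemma \ref{lem:inj} makes $\cF^\vee\otimes\cM_1$ a subbundle of $\cK^0_M$.

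The condition $\widehat\varphi(\theta)\in\theta\otimes\cM_1$ is closed on the nonzero vectors over $G^0$, so it holds for all of them. A linear map for which every nonzero vector is an eigenvector is a scalar. Therefore $\widehat\varphi=\mathrm{id}\otimes\psi$ for a section $\psi$ of $\cM_1$ over $G^0$. Since $G\setminus G^0$ has codimension four, $\psi\in H^0(G,\cM_1)=A_1$.
\end{proof}

\subsection{The modification}
Choose a countable algebraically closed subfield of $\CC$ over which all the data are defined. Let $z_j=(\xi_j,\theta_j)$, for $1\le j\le n$, be independent generic points over this field. Write $P_j=P_{\xi_j}$ and $e_j=e_{z_j}$. For $n$ large, the following hold.
\begin{enumerate}[(a)]
\item $T^0(P_i,P_j)=0$ for $i\ne j$, and $T^0(P_j,P_j)=(P_j)_1$.
\item For each $i$, the map $T^1(P_i,M)\to\bigoplus_{j\ne i}T^1(P_i,P_j)$ is injective.
\item If $\varphi\in T^0(M,M)$ and $e_j\varphi\in(P_j)_1e_j$ for all $j$, then $\varphi\in A_1\cdot\mathrm{id}$.
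\end{enumerate}
Here (a) is Lemma \ref{lem:pairs}. For (b), impose the conditions one point at a time. The kernel obtained so far is defined over the field generated by $z_i$ and the points already used. If it is nonzero, the next point makes it smaller, by Lemma \ref{lem:detect}. The initial dimension is finite and independent of $i$ and $n$. The same argument with Lemma \ref{lem:scalar} gives (c).

Put $P=\bigoplus_jP_j$ and $e=(e_j)$, and form the triangle in $\cD$
\begin{equation}\label{eq:triangle}
M\xrightarrow{\ e\ }P\xrightarrow{\ \rho\ }B\xrightarrow{\ \partial\ }M[1].
\end{equation}
We keep the same letters for shifts and twists of these maps.

\begin{theorem}\label{thm:five}
The map $A_1\to T^0(B,B)$ is surjective. Hence $\dim\Hom_\cD(B,B[2])\le5$.
\end{theorem}
\begin{proof}
Composition with $e$ is injective on $T^0(M,M)$. Indeed, if $e\varphi=0$, then $\varphi$ is a linear form by (c). This form vanishes on every $\xi_j$ by Lemma \ref{lem:inj}, so it is zero. Since $T^{-1}(M,P)=0$, the triangle \eqref{eq:triangle} gives
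\begin{equation}\label{eq:van}
T^0(M[1],B)=0 .
\end{equation}

Now let $\beta\in T^0(B,B)$. The element $\partial\beta\rho\in T^1(P,M)$ is killed by $e$, so it vanishes by (b). Hence $\beta\rho=\rho\psi$ for some $\psi\in T^0(P,P)$. By (a), $\psi$ is diagonal, with entries $\psi_j\in(P_j)_1$.

Since $\rho\psi e=0$, we have $\psi e=e\varphi$ for some $\varphi\in T^0(M,M)$. By (c), $\varphi$ is a linear form $x$, and Lemma \ref{lem:inj} gives $\psi_j=x$ for all $j$. Thus $(\beta-x)\rho=0$, and $\beta=x$ by \eqref{eq:van}. The last assertion follows from \eqref{eq:dual}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:complex}}
We call a class in $K_0(X)$ \emph{ambient} if it extends to $K_0(\fX)$. The classes $[\cO(j)]$ and $[Rq_*p^*L^j]$ are ambient.

\smallskip\noindent\textbf{Step 1.} Write $a=\sum\epsilon_i[\Sigma_i]$, with surfaces $\Sigma_i\subset X$ and $\epsilon_i=\pm1$. Choose a point $y$ outside these surfaces, and put
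$$\Sigma_i'=\{\{x,y\}:x\in\Sigma_i\}\subset G.$$
Resolve $\cO_{\Sigma'_i}$ by sums of powers of $L$. The eighth and ninth syzygies are vector bundles. Modulo the classes $[L^j]$, their classes are $[\cO_{\Sigma_i'}]$ and $-[\cO_{\Sigma_i'}]$. Taking direct sums, we obtain a vector bundle $\cF_0$ of class $\sum\epsilon_i[\cO_{\Sigma_i'}]$ modulo the $[L^j]$.

Apply the construction above to $\cF_0$, and put $E=\Psi B$. Then $\dim\Ext^2(E,E)\le5$ by Theorem \ref{thm:five}.

For $k\gg0$ we have $\widetilde M=Rq_*p^*\cF$. The scheme $p^{-1}(\Sigma'_i)$ consists of two copies of $\Sigma_i$. The map $q$ embeds one and contracts the other. So $[\widetilde M]$ equals $\sum\epsilon_i[\cO_{\Sigma_i}]$, up to ambient classes and classes supported in dimension at most one. By (D3) and \eqref{eq:triangle}, $[E]=\kappa+\kappa'$, where $\kappa'$ is ambient and $\kappa+\sum\epsilon_i[\cO_{\Sigma_i}]$ is supported in dimension at most one. Hence $c_1(\kappa)=0$ and $c_2(\kappa)=a$.

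\smallskip\noindent\textbf{Step 2.} Up to sign, the semiregularity map of Buchweitz and Flenner \cite{BF03} is
$$\sigma_E:\Ext^2(E,E)\to H^3(X,\Omega^1_X),\qquad\sigma_E(\alpha)=\operatorname{Tr}(\operatorname{at}(E)\circ\alpha),$$
where $\operatorname{at}(E)$ is the Atiyah class.

Suppose that $X$ carries a regular integral Hodge class. By Lemma \ref{lem:bound}, it carries a regular algebraic class $b$. Carry out Step 1 with $a=b+(a-b)$. Then $\cF_0$ and $M$ split accordingly, and $\Psi M$ has a direct summand $E'$ such that $\ch_2(E')-b$ remains Hodge over all of $U$. For $v\in H^1(X,T_X)$ we have
$$\sigma_{E'}(v\lrcorner\operatorname{at}(E'))=\pm\,v\lrcorner\ch_2(E')=\pm\,v\lrcorner b.$$
As $b$ is regular, $\sigma_{E'}$ is surjective. So is $\sigma_{\Psi M}$.

By \eqref{eq:dual} and Lemma \ref{lem:detect}, $\Hom_\cD(M,P[2])=0$. So for each $\alpha:M\to M[2]$ there is $\alpha':M[1]\to B[2]$ with $\partial\alpha'=\alpha[1]$. The naturality of the Atiyah class and the cyclic property of the trace give
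$$\sigma_E(\alpha'\partial)=\pm\sigma_{\Psi M}(\alpha).$$
Thus $\sigma_E$ maps a space of dimension at most five onto a space of dimension five. It is therefore an isomorphism. \qed

\section{Proof of Theorem \ref{thm:two}}

We check condition $(\ast)$ of Theorem \ref{thm:criterion}. Let $a$, $Y$ and $u$ be as there. Theorem \ref{thm:complex} gives a complex $E$ on $X=X_u$ with $[E]=\kappa+\kappa'$ and $\sigma_E$ injective. Take a holomorphic disc in $Y$ centered at $u$, with coordinate $t$. Let $X_n$ be the induced family over $\CC[t]/(t^{n+1})$. The class $\ch_2(E)=-a+\ch_2(\kappa')$ remains in $F^2$ along the disc.

We use the semiregularity theorem in the form proved by Pridham \cite[Introduction]{Pr24} (see also \cite{BF03,Pe26}). Suppose that $E$ has been extended to $X_{n-1}$, and let $o\in\Ext^2(E,E)$ be the obstruction to extending it to $X_n$. The theorem says that the horizontal lift of $\ch_2(E)$ to $X_n$ lies in $F^2$ if and only if $\sigma_E(o)$ is killed by
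$$H^3(X,\Omega_X^1)\otimes(t^n)\to\mathbb H^4(X_n,\Omega^{<2}_{rel}).$$
This map is injective, since the relative Hodge--de Rham spectral sequence degenerates and has free terms. Hence $\sigma_E(o)=0$, and so $o=0$.

Thus $E$ extends to all orders. By the Grothendieck existence theorem for complexes \cite[Proposition 3.6.1]{Li06}, it extends to a perfect complex $\mathcal E$ on the family over $\CC[[t]]$. The class $c_2([\mathcal E]-\kappa')$ is represented by a cycle whose horizontal part specializes to a cycle of class $a$. Each horizontal component is a $\CC[[t]]$-point of the relative Hilbert scheme. By Artin approximation, we can replace these points by convergent ones with the same special fibers. So $a$ is algebraic near the center of the disc, hence on the whole disc by (F1).

Such discs cover a neighborhood of $u$ in $Y$. By (F1) again, $a$ is algebraic along $Y$. This proves $(\ast)$, and Theorem \ref{thm:two} follows. \qed

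\section{Proof of Theorem \ref{thm:one}}

Let $x_0,\dots,x_3,y,w$ be coordinates on $\PP(1,1,1,1,2,3)$. Let $\cB$ be a small ball in the space of pairs $(f,g)$ of a quartic and a sextic in $x_0,\dots,x_3$. We assume that
$$S=\{f=0\}\subset\PP^3\qquad\text{and}\qquad C=S\cap\{g=0\}$$
are a smooth surface and a smooth curve. Over $\cB\times\Delta$, where $\Delta$ is a small disc with coordinate $t$, consider the family
$$X_t:\quad w^2=y^3+yf+t^2g.$$
We shall find a parity condition on algebraic classes, and then a Hodge class which violates it.

\subsection{A semistable model}
Put $z=y^2+f$. The equation becomes $w^2=yz+t^2g$, and the total space is singular along $\{w=y=z=t=0\}\cong S$. Blow up this locus. In the $t$-chart the equation is $w'^2=y'z'+g$. In the $y$-chart it is $w'^2=z'+t'^2g$, with $t=yt'$, and the $z$-chart is similar. So the new family is semistable, and $X_t$ is smooth for $t\neq0$. The central fiber is
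$$\widetilde X_0\cup_DW.$$
Here $W\to S$ is the quadric surface bundle $w^2=yz+t^2g$, with homogeneous fiber coordinates $w,y,z,t$. The divisor $D=\{t=0\}\subset W$ is a $\PP^1$-bundle over $S$ with a section, so $H^3(D,\ZZ)=0$. The two rulings of the quadrics define the double cover $\widetilde S\to S$ branched along $C$.

The substitution $y=r^2$, $w=rv$ identifies $X_0$ with the quotient of the smooth quartic double fourfold
$$X':\quad v^2=r^4+f$$
by the involution $\iota(r,v)=(-r,-v)$. The fixed locus is $S$, and $\widetilde X_0=(\operatorname{Bl}_SX')/\iota$.

Since $H^3(D)=0$, the monodromy on $H^4(X_t,\QQ)$ is trivial, and the variation of Hodge structure extends over $\cB\times\Delta$. Over $t=0$ it is the middle cohomology of
$$H^2(D)(-1)\to H^4(\widetilde X_0)\oplus H^4(W)\to H^4(D),$$
by \cite{Cl77,St76}. We work over $\QQ$ and ignore summands of pure type $(2,2)$. Then both outer terms are $H^2(S)(-1)$, while
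$$H^4(\widetilde X_0)=H^4(X')^\iota\oplus H^2(S)(-1),\qquad H^4(W)=H^2(\widetilde S)(-1).$$
The first map is injective and the second is surjective, because the normal bundle of $D$ in $W$ has degree two on the fibers. So over $t=0$ the variation is
\begin{equation}\label{eq:limit}
H^4(X')^\iota\oplus H^2(\widetilde S)^-(-1),
\end{equation}
up to summands of type $(2,2)$. The minus sign denotes the anti-invariant part.

From now on $\Lambda$ is $H^4(X_t,\ZZ)$ modulo torsion, and we use the notation $s_\lambda$, $V_\lambda$ on $\cB\times\Delta$. We also write $s_\beta$ for the $(0,2)$-part of a flat class $\beta$ on $S$ or $\widetilde S$.

\begin{lemma}\label{lem:parity}
There is a class $\nu\in\Lambda\setminus2\Lambda$ with the following property. Take a disc in $\cB\times\Delta$, parametrized by $t$, at whose center $\operatorname{Pic}(S)=\ZZ h$. If $a\in\Lambda$ is algebraic at all points of the punctured disc, then $a\cdot\nu$ is even.
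\end{lemma}
\begin{proof}
Topologically, $X_t$ is obtained by removing tubular neighborhoods of $D$ from $\widetilde X_0$ and $W$, and gluing the remaining pieces $X^\circ$ and $W^\circ$. Their common boundary $\Gamma$ is the circle bundle of $N_{D/W}$ \cite{Cl77}. This description is topologically constant over $\cB$.

Let $\gamma\subset S\setminus C$ be the vanishing sphere of a degeneration of $S$ whose node does not lie on $g=0$. Then $\gamma^2=-2$ and $\gamma\cdot h=0$. On a tubular neighborhood of $\gamma$, the bundle $\cO(1)$ is topologically trivial and $g$ has a square root. So over this neighborhood $W$ is a product with $\PP^1\times\PP^1$, and $D$ is given by the diagonal.

Let $\nu$ be the class of the product of $\gamma$ with the graph of the antipodal map. This cycle lies in $W^\circ$, and it satisfies $\nu^2=4$ and $\nu\cdot h^2=0$. The Chern classes of $X_t$ are integral multiples of powers of $h$, so $(h^2)^\perp$ is an even lattice by Wu's formula. Therefore $\nu\notin2\Lambda$.

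Let $a$ be as in the statement. After a finite base change, $a$ is the class of a family of cycles over the disc. The limit cycle on $X_0\setminus S$ has a closure in $\widetilde X_0$. We obtain an algebraic class $a_1\in H^4(\widetilde X_0,\ZZ)$ which agrees on $X^\circ$ with the class of the nearby cycle. As $H^3(D,\ZZ)=0$, the restriction of the latter class to $W^\circ$ extends to some $a_2\in H^4(W,\ZZ)$. The restrictions of $a_1$ and $a_2$ to $D$ have the same pullback to $\Gamma$. By the Gysin sequence,
$$a_2|_D-a_1|_D\in c_1(N_{D/W})\cdot H^2(D,\ZZ).$$

Let $D_\gamma=\gamma\times\PP^1$ be the preimage of $\gamma$ in $D$. On $D_\gamma$ the class $c_1(N_{D/W})$ is divisible by two. Moreover $[D_\gamma]\equiv\nu$ in $H_4(W,\ZZ/2)$, since the diagonal and the antipodal graph have bidegrees $(1,1)$ and $(1,-1)$. Hence
$$a\cdot\nu\equiv a_2\cdot[D_\gamma]\equiv a_1\cdot[D_\gamma]\pmod2 .$$
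The last number is the intersection of $\gamma$ with the pushforward of $a_1|_D$ to $S$. That pushforward is algebraic, hence a multiple of $h$. So the number is zero.
\end{proof}

\begin{lemma}\label{lem:boundary}
At any point of $\cB\times\{0\}$ there is a real class $\lambda$ of type $(2,2)$ such that:
\begin{enumerate}[\rm(a)]
\item the restriction of $ds_\lambda$ to $T\cB$ is surjective;
\item for every nonzero real primitive $(1,1)$-class $\beta$ on $S$, the differential $ds_\beta$ is nonzero on the kernel of this restriction.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose $\lambda=(\lambda_1,\lambda_2)$ according to \eqref{eq:limit}. The first summand and the surface $S$ depend only on $f$. So it suffices to make $ds_{\lambda_2}$ surjective on the variations of $g$, and to obtain (a) and (b) for $\lambda_1$ and the variations of $f$.

\smallskip\noindent\textbf{Step 1.} By the theory of cyclic covers \cite{EV92},
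$$H^{2,0}(\widetilde S)^-=H^0(\cO_S(3)),\qquad H^{1,1}(\widetilde S)^-=H^1(T_S(-\log C)(3)),$$
where we use $\Omega^1_S(\log C)(-3)\cong T_S(-\log C)(3)$. The derivative of $\omega\in H^0(\cO_S(3))$ in the direction $\dot g$ is the coboundary of $\omega\dot g|_C$ for the sequence
$$0\to T_S(-\log C)(3)\to T_S(3)\to\cO_C(9)\to0 .$$
The Euler and conormal sequences give $h^0(T_S(3))=h^0(\Omega_S^1(3))=20$. Sextics restrict to a space of dimension $73$ on $C$, and a nonzero cubic does not vanish on $C$. So for $\omega\ne0$ the derivatives of $\omega$ span a space of dimension at least $53$.

The map $ds_{\lambda_2}$ fails to be surjective only if $\lambda_2$ is orthogonal to one of these spaces. Since $[\omega]$ varies in $\PP^{19}$, a general real $\lambda_2$ is orthogonal to none of them.

\smallskip\noindent\textbf{Step 2.} Let $J$ be the Jacobian ring of $f$. Then
$$H^{2,2}_{prim}(X')^\iota=J_5\oplus r^2J_3,\qquad H^{1,3}(X')^\iota=r^2J_7,\qquad H^{1,1}_{prim}(S)=J_4.$$
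The automorphism $r\mapsto\sqrt{-1}\,r$ acts on $J_5$ and $r^2J_3$ with eigenvalues $\sqrt{-1}$ and $-\sqrt{-1}$. So these spaces are complex conjugate, and a real class $\lambda_1$ is given by an arbitrary component $r^2c$ with $c\in J_3$.

The map $ds_{\lambda_1}$ is multiplication $c:J_4\to J_7$. By Macaulay duality, it is surjective if and only if $c:J_1\to J_4$ is injective, and the annihilator of its kernel is $cJ_1$. Let $H_\RR\subset J_4$ be the real form given by the real cohomology of $S$. Both (a) and (b) hold if $cx\notin H_\RR$ for all nonzero $x\in J_1$.

Fix such an $x$ and put $d=\dim xJ_3$. The ring $J/x$ is a quotient of a complete intersection of three cubics in three variables, so $d\ge19-6=13$. The space $H_\RR\cap xJ_3$ has real dimension at most $d$. Hence the $c$ with $cx\in H_\RR$ form a subspace of real codimension at least $13$. It is enough to let $x$ vary in the unit sphere $S^7$, so a general $c$ works.
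\end{proof}

\subsection{End of the proof}
Fix $b_0\in\cB$, and take $\lambda$ at $(b_0,0)$ as in Lemma \ref{lem:boundary}. The lattice $\Lambda$ is unimodular and $\nu\notin2\Lambda$. So the rays through the classes $a\in\Lambda$ with $a\cdot\nu$ odd are dense. Take such an $a$ in a narrow cone around $\lambda$.

Conditions (a) and (b) are open, the second by compactness of the unit sphere of classes $\beta$. So in a fixed small polydisc around $(b_0,0)$, the locus $V_a$ is a connected submanifold which meets $\{t=0\}$ transversally, and (b) holds along the intersection. By (b), no nonzero primitive integral class on $S$ stays of type $(1,1)$ on an open part of this intersection. At a very general point of it we therefore have $\operatorname{Pic}(S)=\ZZ h$.

Apply Lemma \ref{lem:parity} to a disc in $V_a$ through such a point. It shows that no odd multiple of $a$ is algebraic along all of $V_a\cap\{t\ne0\}$. By (F1), on the fiber $X$ over a very general point of this locus, no odd multiple of the Hodge class $a$ is algebraic. So the finite group $Z^4(X)$ has even order.

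Finally, every point close to $(b_0,0)$ carries a real class of type $(2,2)$ close to $\lambda$. It is therefore a limit of very general points of the loci $V_a$ above. The map $(f,g,t)\mapsto(f,t^2g)$ is open for $t\neq0$. So our examples are dense in a nonempty Euclidean open set of equations $w^2=y^3+yf+g$, and in particular they are Zariski dense. \qed

\begin{thebibliography}{CHM88}
\bibitem[BO20]{BO20} O. Benoist and J. C. Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. 95 (2020).
\bibitem[BS83]{BS83} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[Bu21]{Bu21} R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Amer. Math. Soc., 2021.
\bibitem[BF03]{BF03} R.-O. Buchweitz and H. Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. 137 (2003).
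\bibitem[CHM88]{CHM88} C. Ciliberto, J. Harris and R. Miranda, \emph{General components of the Noether--Lefschetz locus and their density in the space of all surfaces}, Math. Ann. 282 (1988).
\bibitem[Cl77]{Cl77} C. H. Clemens, \emph{Degeneration of K\"ahler manifolds}, Duke Math. J. 44 (1977).
\bibitem[CP18]{CP18} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Troisi\`eme groupe de cohomologie non ramifi\'ee d'un solide cubique sur un corps de fonctions d'une variable}, \'Epijournal G\'eom. Alg\'ebrique 2 (2018).
\bibitem[CV12]{CV12} J.-L. Colliot-Th\'el\`ene and C. Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. 161 (2012).
\bibitem[dJ04]{dJ04} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).
\bibitem[EV92]{EV92} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
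\bibitem[Fu90]{Fu90} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge Univ. Press, 1990.
\bibitem[HPT19]{HPT19} B. Hassett, A. Pirutka and Y. Tschinkel, \emph{A very general quartic double fourfold is not stably rational}, Algebr. Geom. 6 (2019).
\bibitem[HV11]{HV11} A. H\"oring and C. Voisin, \emph{Anticanonical divisors and curve classes on Fano manifolds}, Pure Appl. Math. Q. 7 (2011).
\bibitem[KMV11]{KMV11} B. Keller, D. Murfet and M. Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compositio Math. 147 (2011).
\bibitem[Ko92]{Ko92} J. Koll\'ar, \emph{Trento examples}, in Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992.
\bibitem[Li06]{Li06} M. Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. 15 (2006).
\bibitem[MO20]{MO20} G. Mongardi and J. C. Ottem, \emph{Curve classes on irreducible holomorphic symplectic varieties}, Commun. Contemp. Math. 22 (2020).
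\bibitem[Or09]{Or09} D. Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, in Algebra, arithmetic, and geometry II, Progr. Math. 270, Birkh\"auser, 2009.
\bibitem[Pe22]{Pe22} A. Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compositio Math. 158 (2022).
\bibitem[Pe26]{Pe26} A. Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, arXiv:2604.00511.
\bibitem[Pr24]{Pr24} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).
\bibitem[Sc19]{Sc19} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).
\bibitem[St76]{St76} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).
\bibitem[St77]{St77} J. Steenbrink, \emph{Intersection form for quasi-homogeneous singularities}, Compositio Math. 34 (1977).
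\bibitem[Vo03]{Vo03} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge Univ. Press, 2003.
\bibitem[Vo06]{Vo06} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. 45 (2006).
\bibitem[Vo07]{Vo07} C. Voisin, \emph{Some aspects of the Hodge conjecture}, Jpn. J. Math. 2 (2007).
\bibitem[Vo13]{Vo13} C. Voisin, \emph{Abel--Jacobi map, integral Hodge classes and decomposition of the diagonal}, J. Algebraic Geom. 22 (2013).
\bibitem[Vo15]{Vo15} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. 201 (2015).
\end{thebibliography}

\end{document}
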